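\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KL}{\mathrm{KL}}

\title{On Gauss sums and Waring's problem for small subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a multiplicative subgroup of $\F_p$ is equidistributed as soon as it has
$p^{1/(\log\log p)^{2-o(1)}}$ elements. This passes Bourgain's threshold $p^{C/\log\log p}$.
We also show that a subgroup of size $p^{\delta}$ is an additive basis of order
$\exp(\delta^{-1/2+o(1)})$, where previous bounds were exponential in $1/\delta$.
The proof combines the fibres $A\cap(A+t)$ of Katz and Koester with Dobrowolski's congruence.
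\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime and $G$ a subgroup of $\F_p^*$. Our subject is the normalized Gauss sum
$$\psi(a)=\frac{1}{|G|}\sum_{x\in G}e^{2\pi i ax/p},$$
together with Waring's problem, which asks for the least $k$ such that the $k$-fold sumset $kG$
is all of $\F_p$. The basic result for small $G$ is due to Bourgain, Glibichuk and
Konyagin \cite{BGK}.

\begin{theorem}\label{BGKthm}
For each $\delta>0$ there is $\epsilon>0$ so that if $p$ is large and $|G|\geq p^{\delta}$, then
$|\psi(a)|\leq p^{-\epsilon}$ for all $a\neq 0$.
\end{theorem}

Much more is expected. The following is a weak form of a conjecture of Montgomery, Vaughan and
Wooley \cite{MVW}.

\begin{conjecture}\label{MVWconj}
If $|G|/\log p\to\infty$, then $\max_{a\neq0}|\psi(a)|\to0$.
\end{conjecture}

Bourgain \cite{B} showed that one can take $\epsilon=e^{-C/\delta}$ in Theorem \ref{BGKthm}, and
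so obtained the conclusion of the conjecture when
$$|G|\geq p^{C/\log\log p}.$$
Later work \cite{Ga,Sh} made the constants explicit and improved them, but to our knowledge the
shape of this threshold has not changed. For Waring's problem, Glibichuk and Konyagin \cite{GK}
showed that $O(4^{1/\delta})$ summands suffice when $|G|\geq p^\delta$. Konyagin \cite{Ko} showed
that $(\log p)^{2+o(1)}$ summands suffice when $|G|\geq\log p$.

The exponential dependence on $1/\delta$ has a simple source. In the sum-product arguments,
multiplying the number of summands by a constant enlarges the sumset only by a fixed power of
$|G|$. We show that this rate of growth is not the truth.

\begin{theorem}\label{Gauss}
There are universal constants $C,c>0$ so that if $p$ is large and
$$\log|G|\geq C\,\frac{(\log\log\log p)^4}{(\log\log p)^2}\,\log p,$$
then $|\psi(a)|\leq\exp(-(\log p)^c)$ for all $a\neq0$.
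\end{theorem}

\begin{theorem}\label{Waring}
There is a universal constant $C$ so that if $p$ is large,
$(\log\log p)^{-2}\leq\delta\leq\frac1{10}$ and $|G|\geq p^\delta$, then $kG=\F_p$ for some
$$k\leq\exp\big(C\delta^{-1/2}\log^2(1/\delta)\big).$$
\end{theorem}

Our starting point is the idea of Katz and Koester \cite{KK} of studying a set $A$ through its
fibres $A[t]=A\cap(A+t)$. Because
\begin{equation}\label{inclusion}
A[t]+B\subset(A+B)[t],
\end{equation}
a typical fibre is nearly invariant under $B$ whenever $A$ is. One may therefore search among
sumsets and fibres for a better structured set without losing contact with $B$. We use this
search to show that polynomially many dilates of a set nearly fill $\F_p$, provided that we may
multiply them by very large integers. We carry it out with entropy, using the tools and the
minimization method of Gowers, Green, Manners and Tao \cite{GGMT}. One step is modelled on the
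principle that an almost invariant subspace lies near an invariant one \cite{W}.

It remains to get rid of the large integers. If there is no short additive relation in $G$, we do
not need them, since the method of \cite{GK} then grows sumsets quickly. If there is one, the
congruence $f(x)^\ell\equiv f(x^\ell) \pmod \ell$ turns it into a way of dividing by the prime
$\ell$ using few summands. This congruence is the basis of Dobrowolski's work \cite{D} on Lehmer's
problem, whose relevance to Gauss sums was first seen by Konyagin \cite{Ko}.

We fall well short of Conjecture \ref{MVWconj}. Also, for fixed $\delta$ the saving in Theorem
\ref{Gauss} is smaller than that in Theorem \ref{BGKthm}. What is new there is the range of $|G|$.

\section{Preliminary Lemmas}

Logarithms are natural and $L=\log p$. Throughout, $p$ exceeds a universal constant and
$$(\log\log p)^{-2}\leq\delta\leq\tfrac1{10}.$$
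Thus $\delta L$ exceeds any fixed power of $1/\delta$. For a set $A$ and a positive integer $k$,
the notation $kA$ means the $k$-fold sumset. Dilates will be clear from the context.

We write $H$ for Shannon entropy, $I$ for mutual information and $\KL$ for relative entropy. For
random variables $X,V$ in a finite abelian group, taken to be independent, put
$$\Gamma(X,V)=H(V+X)-H(V)=I(X;V+X),$$
$$d[X;V]=H(X-V)-\tfrac12H(X)-\tfrac12H(V).$$
Both are nonnegative and depend only on the two laws. The first measures how far $V$ is from being
invariant under $X$. The second is the Ruzsa distance, which obeys the triangle
inequality \cite{T}.

Suppose that $V_1,V_2$ and the pair $(X_1,X_2)$ are independent. We allow $X_1$ and $X_2$ to depend
on each other. Data processing gives
\begin{align}
\Gamma(X_1,V_1+V_2)&\leq\Gamma(X_1,V_1),\label{mono}\\
\Gamma(X_1+X_2,V_1+V_2)&\leq\Gamma(X_1,V_1)+\Gamma(X_2,V_2).\label{dep}
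\end{align}
Indeed, the left side of \eqref{dep} is at most
$I(X_1,X_2;X_1+V_1,X_2+V_2)=H(X_1+V_1,X_2+V_2)-H(V_1)-H(V_2)$. For every $V$ and $W$ we also have
\begin{equation}\label{self}
\Gamma(V,V)\leq2d[V;V],\qquad d[V;V]\leq2d[V;W].
\end{equation}
The first follows from \eqref{mono} and $H(V_1+V_2)\leq H(V_1+V_2-V_3)$ for independent copies
$V_i$ of $V$. The second is the triangle inequality.

We quote the entropic Balog--Szemer\'edi--Gowers lemma and a case of the fibring lemma
\cite[Lemma A.2 and Proposition 4.1]{GGMT}.

\begin{lemma}\label{quoted}
(a) For any jointly distributed $Z,Z'$, with $s$ distributed as $Z+Z'$,
$$\E_s\, d[(Z|Z+Z'=s);(Z'|Z+Z'=s)]\leq3I(Z;Z')+2H(Z+Z')-H(Z)-H(Z').$$
(b) Let $V_1,V_1',V_2,V_2'$ be independent, $U_i=V_i-V_i'$ and $V_i[z]=(V_i|U_i=z)$. With $z_1,z_2$
independent and distributed as $U_1,U_2$,
$$d[U_1;U_2]+\E\,d[V_1[z_1];V_2[z_2]]\leq d[V_1;V_2]+d[V_1';V_2'].$$
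\end{lemma}

We also quote results of Petridis \cite{P} and Sanders \cite[Theorem 1.1]{Sa}.

\begin{lemma}\label{sets}
(a) If $|Y+A|\leq\kappa|Y|$ for nonempty $Y,A\subset\F_p$, then there is a nonempty $Y'\subset Y$ with
$|Y'+A+S|\leq\kappa|Y'+S|$ for every $S$. Moreover $|kA-kA|\leq\kappa^{2k}|Y|$ for all $k$.

(b) If $B$ has density $\beta$ in a finite abelian group, written multiplicatively, then
$BBB^{-1}B^{-1}$ contains a proper symmetric coset progression of rank $O(\log^7\frac2\beta)$ and
density at least $\exp(-O(\log^7\frac2\beta))$.
\end{lemma}

Here is the form of \eqref{inclusion} that we need. When $V,V'$ are uniform on $A$, the variable
$V[z]$ below is uniform on $A[z]$.

\begin{lemma}\label{KK}
Let $V,V'$ be independent, $U=V-V'$ and $V[z]=(V|U=z)$. With $z$ distributed as $U$, every $X$
satisfies
$$\Gamma(X,U)+\E_z\Gamma(X,V[z])\leq\Gamma(X,V)+\Gamma(X,V')+2d[V;V]+2d[V';V'].$$
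\end{lemma}

\noindent{\it Proof.}
The pair $(V+X,V'+X)$ carries the same information as $(V+X,U)$. Hence
\begin{align*}
\E_z\Gamma(X,V[z])&=H(V+X,V'+X)-H(V)-H(V')\\
&=\Gamma(X,V)+\Gamma(X,V')-I(V+X;V'+X).
\end{align*}
Take fresh copies $\tilde V,\tilde V'$. Then $U_1=V-\tilde V'$ and $U_2=\tilde V-V'$ are independent
copies of $U$, and
$$I(V+X;V'+X)\geq I(X+U_1;X-U_2)\geq H(X+U_1)-H(U_1+U_2)=\Gamma(X,U)-\Gamma(U,U).$$
Finally $\Gamma(U,U)\leq\Gamma(V,V)+\Gamma(V',V')$ by \eqref{dep}, and we apply \eqref{self}.
\qed

\vskip.125in

The next lemma is from \cite{GK}. We include its short proof.

\begin{lemma}\label{GKlem}
Let $X,Y\subset\F_p$ be nonempty with $|Y|\geq2$. There are $x_1,x_2\in X$, $y_1,y_2\in Y$ and
$e\in\{0,1\}$ so that
$$\big|(y_1-y_2)X+(x_1-x_2+e(y_1-y_2))Y\big|\geq\tfrac12\min(|X||Y|,p).$$
\end{lemma}

\noindent{\it Proof.}
Let $\Omega$ be the set of ratios $(x_1-x_2)/(y_1-y_2)$ with $y_1\neq y_2$. If $\Omega\neq\F_p$,
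choose $\xi\in\Omega$ with $\xi+1\notin\Omega$. Then $|X+(\xi+1)Y|=|X||Y|$.
If $\Omega=\F_p$, averaging gives $\xi\in\Omega$ for which $x+\xi y=x'+\xi y'$ has at most
$|X||Y|+|X|^2|Y|^2/p$ solutions. Then $|X+\xi Y|\geq\frac12\min(|X||Y|,p)$ by Cauchy--Schwarz.
In either case we clear the denominator.
\qed

\vskip.125in

Our last lemma is a sum-product estimate with polynomial dependence on $\delta$.

\begin{lemma}\label{SP}
Let $V$ take values in $\F_p$, with $\frac\delta2L\leq H(V)\leq(1-\frac\delta2)L$, and write
$\|\xi\|=\Gamma(\xi V,V)$. If $-1\in\Xi\subset\F_p$ and $|\Xi|\geq\frac12p^\delta$, then
$$\max_{\xi\in\Xi}\|\xi\|\geq10^{-5}\delta^6L.$$
\end{lemma}

\noindent{\it Proof.}
Call the maximum $b$, and let $V',V''$ be independent copies of $V$. We have
$$\|\xi\xi'\|\leq\|\xi\|+\|\xi'\|,\qquad \|\xi+\xi'\|\leq\|\xi\|+\|\xi'\|+\|1\|,\qquad\|1\|\leq2b.$$
The first follows from $H(V+\xi\xi'V'')\leq H(V+\xi V'+\xi\xi'V'')$ and \eqref{mono}. The second
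follows from $H(V+(\xi+\xi')V'')\leq H(V+V'+(\xi+\xi')V'')$ and \eqref{dep}. The third is
\eqref{self}, as $\|-1\|=d[V;V]$.

Put $\Xi_0=\Xi$ and $\Xi_{j+1}=3(\Xi_j\Xi_j)-3(\Xi_j\Xi_j)$, where $\Xi_j\Xi_j$ is the product set.
Then $\|\xi\|\leq25^jb$ on $\Xi_j$, while $|\Xi_{j+1}|\geq\frac12\min(|\Xi_j|^2,p)$ by Lemma
\ref{GKlem}. If $2/\delta\leq2^j\leq4/\delta$, then $|\Xi_j|>p/2$, so $\Xi_j+\Xi_j=\F_p$. Therefore
\begin{equation}\label{allxi}
\|\xi\|\leq4(4/\delta)^5b\quad\text{for all }\xi\in\F_p.
\end{equation}

Now let $\xi$ be uniform on $\F_p$ and let $\mu$ be the law of $V$. For any $v,v'$,
$$\E_\xi\Pr(V+\xi V'=v+\xi v')\leq\mu(v)\mu(v')+1/p.$$
Put $a=\min(-\log\mu(V),L)$ and define $a'$ from $V'$ in the same way. Then $\E a\geq H(V)-1$, since
$x\log\frac1{px}\leq\frac1p$ for $x>0$. By Jensen's inequality,
$$\E_\xi H(V+\xi V')+\log2\geq\E\min(a+a',L)\geq\E\Big(a+a'-\frac{aa'}L\Big)=L-\frac{(L-\E a)^2}{L}.$$
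Hence $\E_\xi\|\xi\|\geq H(V)(L-H(V))/L-4\geq\delta L/5$. We compare this with \eqref{allxi}.
\qed

\section{Main result}

For $T\subset\F_p^*$, let $T^{(D)}$ be the set of elements $\pm t_1\cdots t_j$ with $t_i\in T$ and
$0\leq j\leq D$. Both theorems of the introduction come from the following one, in which $T$ is an
arbitrary set.

\begin{theorem}\label{Main}
There is a universal constant $C_0$ so that if $T\subset\F_p^*$ and $|T|\geq p^\delta$, then there are
$$k\leq\exp\big(C_0\delta^{-1/2}\log^2(1/\delta)\big),\qquad D\leq\delta^{-C_0}$$
and $g_1,\dots,g_k\in T^{(D)}$ with
$$|g_1T+\dots+g_kT|\geq p^{1-\delta}.$$
\end{theorem}

We first prove a version in which large integer coefficients are allowed. If it failed, some fibre
would have small doubling and be nearly invariant under translation by dilates of $T$. From that
fibre we would get a variable nearly invariant under multiplication by much of $T$, which Lemma
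\ref{SP} forbids. We then divide into cases according to the size of $nT$, where
$n=\lceil\delta^{-1/2}\rceil$.

\vskip.125in

Set
$$N=\lceil\delta^{-13}\rceil,\qquad Q=N^4,\qquad K=2Q^3.$$
Let $X$ be uniform on $T$. Let $g$ be a product of independent uniform elements of $T$, the number
of factors being uniform on $\{0,\dots,Q-1\}$. Define
$$\II(V)=\E_g\Gamma(gX,V).$$
Then $\II(V)\geq\log|T|-H(V)$. Since $\Gamma(gX,t^{-1}V)=\Gamma(tgX,V)\in[0,L]$, we also have
\begin{equation}\label{folner}
\E_{t\in T}\,\II(t^{-1}V)\leq\II(V)+L/Q.
\end{equation}

\begin{lemma}\label{fibre}
Suppose that
\begin{equation}\label{small}
|u_1g_1T+\dots+u_Kg_KT|\leq p^{1-\delta}
\end{equation}
for all integers $|u_\alpha|\leq2^Q$ and all $g_\alpha\in T^{(Q)}$, where $u_\alpha g_\alpha T$ is a
dilate. Then there is $V_0$ with
$$H(V_0)\leq(1-\delta)L,\qquad d[V_0;V_0]+\II(V_0)\leq28L/Q.$$
\end{lemma}

\noindent{\it Proof.}
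Fix independent copies $g_\alpha,X_\alpha$ of $g,X$ for $1\leq\alpha\leq K$. A \emph{form of type}
$j$ is a variable $\sum_\alpha u_\alpha g_\alpha X_\alpha$ in which each $u_\alpha$ is a sum of $2^j$
independent steps, uniform on $\{-1,0,1\}$. Different forms share the $g_\alpha$ and $X_\alpha$ but use
independent steps. Every entropy in this proof is conditional on all the steps and all the
$g_\alpha$.

Let $W_r$ consist of $r$ forms of each of the types $0,\dots,Q-1$. Let $f(r,j)\in[0,L]$ be the entropy
of a further form of type $j$ given $W_r$. Choose $r,j$ uniformly from $\{0,\dots,Q-1\}$, and let
$Z,Z'$ be two further forms of type $j$. Let $V$ be the random fibre obtained by conditioning $Z$ on
$W_r$ and $Z+Z'$, as well as on $r$, $j$, the steps and the $g_\alpha$. By \eqref{small} we always
have $H(V)\leq(1-\delta)L$.

The sum $Z+Z'$ is a form of type $j+1$. Regarding $Z'$ as part of $W_{r+1}$, we see that
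$I(Z;Z'|W_r)\leq f(r,j)-f(r+1,j)$. On the fibre, $Z'$ is a translate of $-Z$. So Lemma
\ref{quoted}(a) gives
$$\E\,d[V;-V]\leq\E_{r,j}\Big(3\big(f(r,j)-f(r+1,j)\big)+2\big(f(r,j+1)-f(r,j)\big)\Big)\leq\frac{5L}Q,$$
because both sums telescope. By \eqref{self}, $\E\,d[V;V]\leq10L/Q$.

Next we show that the fibre inherits near invariance under $gX$. Fix $r$ and $j$. The vector
$\mathbf Z=(Z,Z',W_r)$ has at most $Q^2$ coordinates. It equals $\sum_\alpha c_\alpha g_\alpha X_\alpha$,
where the integer vectors $c_\alpha$ are independent and identically distributed. Let $\mathbf Z_i$ be
the sum of the first $i$ terms, and let $c_0$ be a further copy of $c_\alpha$. The increments
$$H(\mathbf Z_{i+1})-H(\mathbf Z_i)=\E\,\Gamma(c_0gX,\mathbf Z_i)$$
are nonincreasing by \eqref{mono}, and their sum is at most $Q^2L$. Thus
$\E\,\Gamma(c_0gX,\mathbf Z_{K/2})\leq L/Q$.

Put $e=(1,-1,0,\dots,0)$. Let $c$ be $c_0$ conditioned on the first steps of its first two
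coordinates being $1$ and $-1$. By the symmetry of the steps, $e-c$ is distributed as $c_0$
conditioned on those two steps being $0$. Each condition has probability $\frac19$. Applying
\eqref{dep} to $egX=cgX+(e-c)gX$ and the two halves of $\mathbf Z$, we find
$$\E\,\Gamma(egX,\mathbf Z)\leq18L/Q.$$
Adding $egX$ to $\mathbf Z$ changes neither $Z+Z'$ nor $W_r$. Hence the left side equals
$$H(Z+gX\,|\,Z+Z',W_r,g)-H(Z\,|\,Z+Z',W_r),$$
whose average over $r,j$ is $\E\,\II(V)$. Some value of $V$ therefore serves as $V_0$.
\qed

\begin{lemma}\label{dilates}
The inequality \eqref{small} fails for some integers $|u_\alpha|\leq2^Q$ and some $g_\alpha\in T^{(Q)}$.
\end{lemma}

\noindent{\it Proof.}
Suppose not. For $1\leq\tau\leq2$ and variables $V_1,V_2$ in $\F_p$, define
$$\Phi_\tau(V_1,V_2)=\tau\big(H(V_1)+H(V_2)\big)+N\big(\II(V_1)+\II(V_2)\big)+N^3d[V_1;V_2].$$
Let $\phi(\tau)$ be its minimum, which exists by compactness. Testing with $(V_0,V_0)$ gives
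$$\phi(\tau)\leq2\tau(1-\delta)L+28L/N\leq4L.$$
The function $\phi$ is concave, with slopes in $[0,2L]$. So for some $\tau=1+i/N$ with $0<i<N$,
\begin{equation}\label{second}
2\phi(\tau)-\phi(\tau-\tfrac1N)-\phi(\tau+\tfrac1N)\leq4L/N^2.
\end{equation}
Take a minimizer for this $\tau$, with $H(V_1)\leq H(V_2)$. Then $\II(V_1)\leq4L/N$, and
$d[V_i;V_i]\leq8L/N^3$ by \eqref{self}. Also
\begin{equation}\label{window}
\tfrac\delta2L\leq\log|T|-\II(V_1)\leq H(V_1)\leq(1-\delta)L+14L/N\leq(1-\tfrac\delta2)L.
\end{equation}

Let $t$ be uniform on $T$. Given $t$, let $V_i'$ be an independent copy of $t^{-1}V_i$. We test the
differences $U_i=V_i-V_i'$ and the fibres $V_i[z_i]$ of Lemma \ref{quoted}(b). The chain rule gives
$$H(U_i)+\E H(V_i[z_i])=2H(V_i),\qquad H(U_i)-\E H(V_i[z_i])=2d[V_i;t^{-1}V_i].$$
Lemma \ref{KK} and \eqref{folner} give, on average over $t$,
$$\II(U_i)+\E\,\II(V_i[z_i])\leq2\II(V_i)+32L/N^3+L/N^4.$$
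Together with Lemma \ref{quoted}(b), these show that
$$\E\big(\Phi_\tau(U_1,U_2)+\Phi_\tau(V_1[z_1],V_2[z_2])\big)\leq2\phi(\tau)+66L/N^2.$$
On the other hand $\Phi_{\tau-1/N}(U_1,U_2)\geq\phi(\tau-\frac1N)$ and
$\Phi_{\tau+1/N}(V_1[z_1],V_2[z_2])\geq\phi(\tau+\frac1N)$. So the same expectation is at least
$$\phi(\tau-\tfrac1N)+\phi(\tau+\tfrac1N)+\frac2N\,\E_t\,d[V_1;t^{-1}V_1].$$
By \eqref{second} we conclude that $\E_t\,d[V_1;t^{-1}V_1]\leq35L/N$.

Apply Lemma \ref{SP} to $V_1$, as \eqref{window} permits. For at least half of the $t\in T$ we have
$\|-t^{-1}\|=d[V_1;t^{-1}V_1]\leq70L/N$, and the same bound holds for $\|-1\|$. This is a
contradiction, since $70/N<10^{-5}\delta^6$.
\qed

\subsection{The Large sumset case: ($|nT|\geq2p^{n\delta/2}$)}

Put $Y=X_1=nT$, and obtain $X_{i+1}$ by applying Lemma \ref{GKlem} to $X_i$ and $Y$. Then
$$|X_{i+1}|\geq\min(p^{n\delta/2}|X_i|,\,p/2).$$
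Since $n^2\delta\geq1$, we have $|X_{2n}|\geq p/2$.

Suppose $X_i$ lies in a sum of $k_i\geq n$ dilates of $T$ by elements of $T^{(i)}$. Then $y_1-y_2$ is
a sum of $2n$ elements of $T^{(1)}$, and $x_1-x_2$ is a sum of $2k_i$ elements of $T^{(i+1)}$. Hence
$X_{i+1}$ lies in a sum of at most
$$2nk_i+n(2k_i+2n)\leq6nk_i$$
dilates of $T$ by elements of $T^{(i+1)}$. This proves Theorem \ref{Main} in the present case, with
$k\leq(6n)^{2n}$ and $D=2n$.

\subsection{The Small sumset case: ($|nT|<2p^{n\delta/2}$)}

For a prime $\ell$, consider the polynomials in $2n$ variables
$$\xi=\sum_{i=1}^n(x_i-x_{n+i}),\qquad\theta=\sum_{i=1}^n(x_i^\ell-x_{n+i}^\ell).$$

\begin{lemma}\label{relation}
There are a prime $\ell$ with $4n\leq\ell=O(n\log n)$ and a point $t\in T^{2n}$ with $\xi(t)=0$ and
$\theta(t)\neq0$.
\end{lemma}

\noindent{\it Proof.}
Let $\ell_1<\dots<\ell_n$ be the first $n$ primes above $4n$, so that $\ell_n=O(n\log n)$. If the
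lemma fails for all of them, then on $T^n$ the vector
$$F(x)=\Big(\sum_{i=1}^n x_i^{\ell_j}\Big)_{j\leq n}$$
is determined by $\sum x_i$. Thus $|F(T^n)|\leq|nT|$.

The Jacobian of $F$ is $\ell_1\cdots\ell_n\det(x_i^{\ell_j-1})$, a nonzero polynomial over $\F_p$ of
degree at most $n\ell_n$. By the Schwartz--Zippel lemma it is nonzero on at least half of $T^n$. By
B\'ezout's theorem each fibre of $F$ has at most $\ell_n^n$ points with nonzero Jacobian. So
$|nT|\geq|T|^n/(2\ell_n^n)\geq2p^{n\delta/2}$, contrary to assumption.
\qed

\vskip.125in

Since $\xi^\ell\equiv\theta\pmod\ell$, the polynomial $\eta=(\theta-\xi^\ell)/\ell$ has integer
coefficients. The sum of their absolute values is at most $(2n)^\ell$. At our point,
\begin{equation}\label{divide}
\ell\,\eta(t)=\theta(t)\neq0\quad\text{in }\F_p.
\end{equation}
Because $\theta$ has at most $\ell/2$ terms, multiplication by $\eta(t)$ makes large integers
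smaller. Write $\|P\|_\infty$ for the largest absolute value of a coefficient of $P$.

\begin{lemma}\label{contract}
For each integer $|u|\leq2^Q$ there is an integer polynomial $P$ of degree at most $\ell Q$ with
$$P(t)=\eta(t)^Qu,\qquad\|P\|_\infty\leq1+2\ell(2n)^\ell.$$
\end{lemma}

\noindent{\it Proof.}
Given an integer polynomial $P$, write $P=\ell P_1+P_0$ with $\|P_1\|_\infty\leq\|P\|_\infty/\ell$ and
$\|P_0\|_\infty<\ell$. Put $P'=\theta P_1+\eta P_0$. Then $\deg P'\leq\deg P+\ell$, and
$P'(t)=\eta(t)P(t)$ by \eqref{divide}. Moreover
$$\|P'\|_\infty\leq\frac{2n}{\ell}\|P\|_\infty+\ell(2n)^\ell\leq\frac12\|P\|_\infty+\ell(2n)^\ell.$$
We start from the constant $u$ and repeat this $Q$ times.
\qed

\vskip.125in

Such a polynomial has at most $(\ell Q+1)^{2n}$ monomials. Take $u_\alpha,g_\alpha$ from Lemma
\ref{dilates}. The set
$$\eta(t)^Q(u_1g_1T+\dots+u_Kg_KT)$$
has more than $p^{1-\delta}$ elements, since $\eta(t)\neq0$. By Lemma \ref{contract} it lies in a sum
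of at most
$$K(\ell Q+1)^{2n}\big(1+2\ell(2n)^\ell\big)=\exp\big(O(\delta^{-1/2}\log^2(1/\delta))\big)$$
dilates of $T$ by elements of $T^{(\ell Q+Q)}$. This completes the proof of Theorem \ref{Main}.
\qed

\subsection{Waring's problem}

We prove Theorem \ref{Waring}. Theorem \ref{Main} with $T=G$ shows that $A=kG$ satisfies
$|A-A|\geq p^{0.9}$. Ruzsa's triangle inequality gives
$$|A+A|^2\geq|A||A-A|\geq|A-A|^{3/2},$$
so $B=2kG$ has at least $p^{0.675}$ elements. For $a\neq0$, Cauchy--Schwarz and Parseval give
$|\sum_{x,y\in B}e^{2\pi iaxy/p}|\leq\sqrt p\,|B|$. Hence each element of $\F_p$ has at least
$|B|^{12}/p-p^3|B|^6>0$ representations as a sum of six products of two elements of $B$. Each product
lies in $(4k^2)G$, so $(24k^2)G=\F_p$.
\qed

\subsection{Gauss sums}

We prove Theorem \ref{Gauss}. Put
$$\delta=C_1\frac{(\log\log\log p)^4}{(\log\log p)^2},\qquad R=\lceil L^c\rceil,$$
and assume $|G|\geq p^{10\delta}$. The exponents in the expressions $R^{O(1)}$ below are universal. We
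choose $c$ so small that all these expressions are at most $\sqrt L$, which is $o(\delta L)$. We then
choose $C_1$ so large that $k$, $D$ and $1/\delta$ in Theorem \ref{Main} are less than $R$. This is
possible because $\log k\leq4C_0C_1^{-1/2}\log L$.

Call a subset of $G$ \emph{dense} if its density is at least $\exp(-R^{O(1)})$. Suppose that
$|\psi(a)|\geq e^{-R}$ for some $a\neq0$. We will build a set $T$ violating Theorem \ref{Main}. The
first step uses the conditioning argument known as correlation rounding \cite{RT}.

\begin{lemma}\label{dense}
There is a dense $A_0\subset G$ with $|R^{31}A_0-R^{31}A_0|\leq p^{1-5\delta}$.
\end{lemma}

\noindent{\it Proof.}
Set
$$k_1=R^{34},\quad k_2=2Rk_1,\quad k_3=k_1k_2,\quad M=2R^3k_3,\quad m=2Mk_3,\quad\Delta=Rm+1.$$
Let $\Sigma=\{s:|\psi(as)|\geq e^{-\Delta}\}$. By Parseval, $|\Sigma|\leq e^{2\Delta}p/|G|$. For
independent uniform $x_1,\dots,x_m\in G$ we have $\E\,\psi(a\sum x_i)=\psi(a)^m$. So
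$\sum x_i\in\Sigma$ with probability at least $e^{-\Delta}$. Condition on this event. The $x_i$ are now
exchangeable, with joint entropy at least $m\log|G|-\Delta$.

The numbers $e_i=\log|G|-H(x_{i+1}|x_1,\dots,x_i)$ are nonnegative and nondecreasing, with sum at most
$\Delta$. Thus $e_{m/2}\leq3R$, and there is $i\leq m/2-k_3$ with $e_{i+k_3}-e_i\leq3R/M$. Let $\mu$ be
the random law of $x_{i+1}$ given $x_1,\dots,x_i$, and let $S_j$ be a sum of $j$ independent samples
from $\mu$.

Consider the block $(x_{i+1},\dots,x_{i+k_3})$ given $x_1,\dots,x_i$. Its relative entropy with respect
to $\mu^{\otimes k_3}$ is on average
$$\sum_{j<k_3}(e_{i+j}-e_i)\leq2/R^2.$$
By Pinsker's inequality the total variation distance is on average at most $1/R$. Fano's inequality
now gives
$$\E H(S_{k_3})\leq H(x_{i+1}+\dots+x_{i+k_3})+L/R+1.$$
Given the variables outside the block, the sum over the block lies in a translate of $\Sigma$. The
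mutual information between the block and those variables is at most $\Delta$. Therefore
$$\E H(S_{k_3})\leq\log|\Sigma|+\Delta+L/R+1\leq(1-8\delta)L.$$
Also $\E(\log|G|-H(\mu))=e_i\leq3R$. Averaging $H(S_{k_3})+\frac{\delta L}{3R}(\log|G|-H(\mu))$, we may
fix $\mu$ with
$$H(S_{k_3})\leq(1-7\delta)L,\qquad H(\mu)\geq\log|G|-3R^2.$$

The $\mu$-average of $\KL(S_{k_2}+x\,\|\,S_{k_2+1})$ is $H(S_{k_2+1})-H(S_{k_2})$, which is at most
$L/k_2$ by \eqref{mono}. Let $A_0$ be the set of $x\in G$ for which this relative entropy is at most
$2L/k_2$. Then $\mu(A_0)\geq\frac12$, so the bound on $H(\mu)$ shows that $A_0$ is dense.

By data processing, every $z\in k_1A_0$ satisfies
$$\KL(S_{k_3}+z\,\|\,S_{k_3+k_1})\leq2k_1L/k_2=L/R.$$
If $Z$ is uniform on $k_1A_0$, it follows that $\Gamma(Z,S_{k_3})\leq L/R$. Hence
$$\log|k_1A_0|\leq H(Z+S_{k_3})\leq(1-6\delta)L.$$
Finally, some $1\leq j<k_1$ has $|jA_0+A_0|\leq p^{1/(k_1-1)}|jA_0|$, and we apply Lemma \ref{sets}(a)
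with $Y=jA_0$.
\qed

\vskip.125in

To gain multiplicative structure we pass to fibres once more, this time in the group $G$.

\begin{lemma}\label{mult}
Let $A\subset G$ have density $\beta>0$ and let $q\geq1$ be an integer. There are $A'\subset A$ with
$|A'|\geq(\beta/2)^q|A|$ and $B\subset G$ of density at least $\beta/2$ so that
$$|gA'+S|\leq p^{1/q}|qA+S|$$
for all $g\in B$ and all $S\subset\F_p$. Here $gA'$ is a dilate and $qA$ is a sumset.
\end{lemma}

\noindent{\it Proof.}
Start with $E_0=A$. Given $E_i$ with $i<q$, let $B$ be the set of $g\in G$ with
$|E_i\cap g^{-1}A|\geq\frac\beta2|E_i|$. By averaging, $B$ has density at least $\beta/2$. If some
$g\in B$ has
$$|(q-i)(E_i\cap g^{-1}A)|<p^{-1/q}|(q+1-i)E_i|,$$
set $E_{i+1}=E_i\cap g^{-1}A$ and continue. Reaching $E_q$ would give $|E_q|<1$, so the process stops at
some $A'=E_i$ with $i<q$.

For $g\in B$, put $Y=(q-i)(A'\cap g^{-1}A)$. Then $Y+A'\subset(q+1-i)A'$, so $|Y+A'|\leq p^{1/q}|Y|$.
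Lemma \ref{sets}(a), dilated by $g$, gives $|gA'+S|\leq p^{1/q}|gY+S|$. It remains to note that
$gY\subset(q-i)A$.
\qed

\vskip.125in

Apply Lemma \ref{mult} four times, starting from $A_0$, with $q=R^{16},R^8,R^4,R^2$ in that order. We
obtain dense sets $A_1\supset\dots\supset A_4$ and $B_1,\dots,B_4$. The inequality in the lemma survives
dilation by any nonzero element.

Consider a sum of at most $R$ dilates of $A_4$ by elements of $\pm B_1B_2B_3B_4$. We replace its
summands, one at a time, by sums of dilates of $A_3$, and then pass to $A_2$, $A_1$ and $A_0$. The
numbers of summands are at most $R,R^3,R^7,R^{15},R^{31}$ in turn, so each of the four rounds costs a
factor of at most $p^{1/R}$. By Lemma \ref{dense},
\begin{equation}\label{final}
|g_1A_4+\dots+g_kA_4|\leq p^{4/R}p^{1-5\delta}<p^{1-\delta}
\end{equation}
whenever $k\leq R$ and $g_i\in\pm B_1B_2B_3B_4$.

By averaging there are $b_2,b_3,b_4\in G$ for which
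$$B=B_1\cap b_2^{-1}B_2\cap b_3B_3^{-1}\cap b_4B_4^{-1}$$
is dense. With $b=b_2b_3b_4$ we have $bBBB^{-1}B^{-1}\subset B_1B_2B_3B_4$. By Lemma \ref{sets}(b), the
set $BBB^{-1}B^{-1}$ contains a dense proper symmetric coset progression $P$ of rank $R^{O(1)}$. Divide
its side lengths by $R$ and round down. This gives a dense set $P'$ with $P'^{(R)}\subset\pm P$.

By averaging again, there is $x\in G$ for which $T=P'\cap x^{-1}A_4$ is dense. In particular
$|T|\geq p^\delta$. If $k\leq R$ and $g_1,\dots,g_k\in T^{(R)}$, then
$$bx(g_1T+\dots+g_kT)\subset bg_1A_4+\dots+bg_kA_4,$$
and this has fewer than $p^{1-\delta}$ elements by \eqref{final}. That contradicts Theorem \ref{Main}.
Hence $|\psi(a)|<e^{-R}$ for all $a\neq0$, and Theorem \ref{Gauss} is proved.
\qed

\end{document}
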